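# The finite basis problem for matrix algebras in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be an infinite field of characteristic 2. We prove that the polynomial identities of $M_n(K)$ have no finite basis for any $n\ge4$. This answers the question whether every finite-dimensional associative algebra is finitely based. The rings $M_n(\mathbb Z)$, $n\ge4$, are not finitely based either. We also prove that $M_2(K)$ is finitely based, although its central polynomials are not finitely generated.

## 1. Introduction

### Previous results

An algebra is *finitely based* if all its polynomial identities follow from finitely many of them. Associative algebras are finitely based in characteristic 0 (Kemer [Ke]), and so are finite associative rings (Kruse [Kr], L'vov [Lv]). Belov [Be], Grishin [Gr] and Shchigolev [Sh1] constructed non-finitely based varieties in positive characteristic. The following problems have remained open.

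1. *Is every finite-dimensional associative algebra finitely based?* In [GKS] this is called "one of the most interesting and long-standing open problems in the area". It is listed as open in the 2026 paper [BMD].

2. *Is $M_2(K)$ finitely based when $K$ is infinite of characteristic 2?* It is finitely based in odd characteristic (Koshlukov [Ko]). Motivated by Vaughan-Lee's theorem on the Lie algebra $\mathfrak{gl}_2(K)$, Drensky conjectured a negative answer in characteristic 2; see [Dr]. Recently dos Santos [dS] determined the multilinear identities up to degree 7.

3. *Can the central polynomials of a finite-dimensional algebra fail to be finitely generated as a T-space* [GKS, Problem 2]? *Can those of any algebra fail to be finitely generated as a T-subalgebra* [DK]? For T-spaces, the infinite-dimensional Grassmann algebra in odd characteristic is an example [BR, BKKS].

Here a *central polynomial* is one whose values are all central, so identities are included. A *T-space* or *T-subalgebra* is a subspace or subalgebra of the free algebra that is stable under all endomorphisms.

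### New results

Throughout, $K$ is an infinite field of characteristic 2.

**Theorem A.** *For every $n\ge4$ and every $N$, some identity of the ring $M_n(\mathbb Z)$ does not follow, over $K$, from the identities of $M_n(K)$ in at most $N$ variables. Hence neither the $K$-algebra $M_n(K)$ nor the ring $M_n(\mathbb Z)$ is finitely based.*

**Theorem B.** *The central polynomials of $M_2(K)$ are not finitely generated as a T-subalgebra, and hence not as a T-space. This remains true modulo the identities of $M_2(K)$.*

**Theorem C.** *The algebra $M_2(K)$ is finitely based.*

These settle the three problems, and Theorem C disproves Drensky's conjecture. We do not decide the case of $M_3(K)$, or Problem 1 restricted to odd characteristic. Our proof of Theorem C does not give an explicit basis.

### The method

We start from the argument of Bekh-Ochir and Rankin [BR]. They use products of the polynomials $[x,y]x^{p-1}y^{p-1}$, which also occur in Shchigolev's work [Sh2]. Modulo the identity $[[x,y],z]=0$ and the span of commutators, these products are additive in each variable and satisfy a Frobenius-twisted Leibniz rule. Substitution therefore cannot turn short products into long ones.

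We take $p=2$ and apply this idea to the *traces* of these products on $2\times2$ matrices:
$$w_m=[x_1,x_2]\cdots[x_{2m-1},x_{2m}]\,x_1x_2\cdots x_{2m},\qquad z_m=\operatorname{tr}w_m .$$
Section 3 shows that $z_m$ cannot be obtained from central polynomials in few variables. Section 4 shows that $z_m$ is nevertheless a central polynomial. Section 5 turns it into an identity of $M_n$. Section 6 proves Theorem C, using the same model of the identity $[[x,y],z]=0$.

### Notation and quoted results

Let $F=K\langle x_1,x_2,\dots\rangle$ be the free unital algebra. A *substitution* is an endomorphism of $F$. Long commutators are left-normed. For a $2\times2$ matrix $a$, put $\bar a=\operatorname{tr}(a)-a$, so that $\overline{ab}=\bar b\bar a$ and $a\bar a=\det a$.

A map $q$ between vector spaces is *quadratic* if $q(\alpha f)=\alpha^2q(f)$ and its *polar form* $q(f+g)-q(f)-q(g)$ is bilinear.

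Besides the Cayley–Hamilton and Amitsur–Levitzki identities, we use three known results.

**Fact 1** (Vaccarino [Va], building on Donkin and Zubkov). *Let $C_N$ be the algebra of conjugation-invariant polynomial functions on $M_2(K)^N$, and let $F_N=K\langle x_1,\dots,x_N\rangle$. Then $C_N$ is generated by the functions $\det f$, $f\in F_N$. If $B$ is a commutative algebra and $q:F_N\to B$ is quadratic and multiplicative with $q(1)=1$, then there is a unique homomorphism $\phi:C_N\to B$ with $\phi(\det f)=q(f)$.*

This restates the isomorphism between $C_N$ and the abelianization of the algebra of symmetric tensors in $F_N\otimes F_N$. By uniqueness, it also holds for $F$ and $C=\bigcup_N C_N$.

**Fact 2** (D. E. Cohen; see [HS]). *For each $r$, the ring $K[y_{ki}:1\le k\le r,\ i\ge1]$ satisfies the ascending chain condition on ideals stable under all permutations of the index $i$.*

**Fact 3** (Cohn [Co]). *Every left ideal of a free associative algebra over a field is a free module.*

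## 2. The trace algebra and differential forms

Let $T$ be the $K$-algebra generated by generic $2\times2$ matrices $x_i$ and all the traces $\operatorname{tr}f$, $f\in F$. It contains $C$. The kernel of $F\to T$ is the ideal of identities of $M_2(K)$. We use the same letter for an element of $F$ and its images.

**Lemma 2.1.** *Let $A$ be an algebra with a unital homomorphism $F\to A$ and a unital antihomomorphism $F\to A$, $f\mapsto f^*$. Suppose $t(f)=f+f^*$ is central for every $f\in F$. Then $F\to A$ factors through a homomorphism $T\to A$ with $\operatorname{tr}f\mapsto t(f)$.*

*Proof.* We may assume that the two images of $F$ generate $A$. The elements $f$ and $f^*$ commute, and
$$t(fg)+t(gf)=[f,g]+[g^*,f^*]=0.$$
Expanding $t(fg)f=f\,t(gf)$ gives $g^*f^*f=ff^*g^*$. So $\nu(f)=ff^*$ lies in the centre $Z$ of $A$, and $\nu$ is multiplicative.

Form the commutative algebra $Z\oplus A\varepsilon$ with $(A\varepsilon)^2=0$. Adjoin a free variable $y$ to $F$, and write a polynomial as
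$$f=f_0+\sum a_iyb_i+(\text{terms of higher degree in }y).$$
The map
$$q(f)=\nu(f_0)+\varepsilon\sum b_if_0^*a_i$$
is quadratic. If $g=g_0+\sum a_j'yb_j'+\cdots$, then the coefficient of $\varepsilon$ in $q(fg)$ is
$$\sum b_ig_0g_0^*f_0^*a_i+\sum b_j'g_0^*f_0^*f_0a_j'
=\nu(g_0)\sum b_if_0^*a_i+\nu(f_0)\sum b_j'g_0^*a_j'.$$
So $q$ is multiplicative, and Fact 1 gives a homomorphism $\phi$. Since $\operatorname{tr}f=\det(1+f)-\det f-1$, we have $\phi(\operatorname{tr}f)=t(f)$ and $\phi(\operatorname{tr}(fy))=\varepsilon f$ for $f\in F$.

If $\sum c_jf_j=0$ in $T$, with $c_j\in C$ and $f_j\in F$, then $\sum c_j\operatorname{tr}(f_jy)=0$. Hence $\sum\phi(c_j)f_j=0$ in $A$. Thus $\sum c_jf_j\mapsto\sum\phi(c_j)f_j$ is well defined, and it is the required homomorphism. ∎

Let $\Omega$ be the algebra generated by elements $x_i$ and central elements $t_i$, with relations
$$t_i^2=0,\qquad [x_i,x_j]=t_it_j .$$
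It is an iterated Ore extension of $K[t_1,t_2,\dots]/(t_i^2)$. It has the basis of monomials $x_1^{\alpha_1}x_2^{\alpha_2}\cdots\prod_{i\in I}t_i$. The parity of $|I|$ gives a grading $\Omega=\Omega^{\rm ev}\oplus\Omega^{\rm odd}$.

Let $d$ be the derivation with $dx_i=t_i$ and $dt_i=0$. In characteristic 2 the map $d^2$ is a derivation, so $d^2=0$. We call elements of $\ker d$ *closed* and elements of $d\Omega$ *exact*. This is a characteristic 2 version of differential forms with the Fedosov product; compare [FS].

The derivations $a\mapsto[a,x_j]$ and $a\mapsto da\,t_j$ agree on generators, so they are equal. In particular, closed elements are central. Comparing derivations in $b$ now gives
$$[a,b]=da\,db\quad\text{and so}\quad (da)^2=0\qquad(a,b\in\Omega).\tag{1}$$
Consequently $a^*=a+da$ is an involutive antiautomorphism. Put $\nu(a)=aa^*$. Lemma 2.1 gives a homomorphism
$$\pi:T\to\Omega,\qquad \pi(f)=f,\quad\pi(\operatorname{tr}f)=df,\quad\pi(\det f)=\nu(f).$$
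The elements $\nu(a)$ are closed, so $\pi(C)$ consists of closed elements. The polar form of $\nu$ is $ab^*+ba^*=d(ab^*)$.

By (1), every substitution $\theta$ induces an endomorphism of $\Omega$ with $x_i\mapsto\theta x_i$ and $t_i\mapsto d(\theta x_i)$. It preserves parity and commutes with $d$ and $\pi$.

**Lemma 2.2.** *Let $\mathfrak a$ be the ideal of $F$ generated by the $[a,b,c]$, where $a,b,c$ are nonempty words of total length at most 4. Then $F/\mathfrak a\cong\Omega^{\rm ev}$. In particular, $\mathfrak a$ contains all triple commutators and all identities of $M_2(K)$.*

*Proof.* By (1), $\mathfrak a$ maps to zero in $\Omega$. Modulo $\mathfrak a$, the elements $c_{ij}=[x_i,x_j]$ are central, and
$$0=[x_i,x_jx_k,x_l]=c_{ij}c_{kl}+c_{ik}c_{jl}.$$
So a product of the $c_{ij}$ is symmetric in all its indices, and it vanishes when two indices coincide. Thus $F/\mathfrak a$ is spanned by the elements $x_1^{\alpha_1}x_2^{\alpha_2}\cdots c_{i_1i_2}\cdots c_{i_{2k-1}i_{2k}}$ with $i_1<\dots<i_{2k}$. These map to a basis of $\Omega^{\rm ev}$. The last assertion follows from (1) and the existence of $\pi$. ∎

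## 3. An obstruction for central polynomials

For $g\in F$, consider the closed element $\omega(g)=g\,dg$ of $\Omega$. Put
$$\omega_i=x_it_i,\qquad D_i=\nu(x_i)=x_i^2+\omega_i,\qquad P=K[D_1,D_2,\dots]\subset\Omega .$$
The image of $w_m$ in $\Omega$ is $\omega_1\cdots\omega_{2m}$.

Let $H_N$ be the sum of $d\Omega$ and the $P$-span of all products of at most $N$ of the $\omega_i$. Exact elements form an ideal in the algebra of closed elements, so $H_NH_{N'}\subset H_{N+N'}$.

The next lemma is our form of the key idea of [BR].

**Lemma 3.1.** *For $g\in F$ we have $\nu(g)\in H_0$ and $\omega(g)\in H_1$. If a closed element $a\in\Omega$ involves only the indices $1,\dots,N$, then $\theta a\in H_N$ for every substitution $\theta$.*

*Proof.* The map $\nu$ is multiplicative and its polar form is exact, so $\nu(g)\in H_0$. By (1),
$$\omega(f+g)=\omega(f)+\omega(g)+d(fg),$$
$$\omega(fg)=f^2\omega(g)+g^2\omega(f)=\nu(f)\omega(g)+\nu(g)\omega(f).$$
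Since $\omega$ vanishes on constants, induction gives $\omega(g)\in H_1$.

As a complex, the subalgebra of $\Omega$ on the indices $1,\dots,N$ is the tensor product of the complexes $K[x_i,t_i]/(t_i^2)$. The cohomology of the $i$-th factor is spanned by the elements $x_i^{2k}$ and $x_i^{2k}\omega_i$. These lie in $K[D_i]+K[D_i]\omega_i$, which $\theta$ maps into $H_1$. The Künneth formula finishes the proof. ∎

**Lemma 3.2.** *If $2m\ge N+2$, then $\omega_1\cdots\omega_{2m}\notin H_N+\Omega^{\rm odd}$.*

*Proof.* Give $x_i$ and $t_i$ the same multidegree. Let $\lambda$ be the linear functional that equals 1 on the even basis monomials of multidegree $(2,\dots,2)$ in the indices $1,\dots,2m$, and 0 on all other basis monomials. Then $\lambda(\omega_1\cdots\omega_{2m})=1$ and $\lambda(\Omega^{\rm odd})=0$.

The map $d$ preserves multidegree and is zero in this multidegree, so $\lambda(d\Omega)=0$. It remains to evaluate $\lambda$ on $\prod_{i\in I}\omega_i\prod_{i\notin I}D_i$, where the indices range over $1,\dots,2m$ and $|I|\le N$. With $k=2m-|I|\ge2$, this product is a sum of $2^k$ basis monomials, exactly $2^{k-1}$ of which are even. So $\lambda$ vanishes on it. ∎

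The map $\pi$ does not detect $z_m$, because $dw_m=0$. We construct a refinement that sends $\operatorname{tr}f$ to the class of $f$ itself.

Write $\{a\}$ for the class of $a$ in the $P$-module $\Omega/H_0$. By (1), $\{ab\}=\{ba\}$. Define a product by
$$\{a\}\{b\}=\{a\,db\}.$$
The right side vanishes if $a$ or $b$ is closed, so the product is well defined. It is $P$-bilinear. It is commutative because $a\,db+b\,da=d(ab)$. It is associative because both bracketings of $\{a\}\{b\}\{c\}$ give $\{a\,db\,dc\}$. Hence
$$B=P\oplus\Omega/H_0$$
is a commutative unital $P$-algebra.

**Lemma 3.3.** *There is a homomorphism $\phi:C\to B$ such that*
$$\phi(\operatorname{tr}f)=\{f\},\qquad\phi(c)\{a\}=\{\pi(c)a\}\qquad(f\in F,\ c\in C,\ a\in\Omega).$$

*Proof.* The bilinear map $\beta(f,g)=\{fg^*\}$ on $F$ is alternating, by Lemma 3.1. So there is a unique quadratic map $q:F\to B$ with polar form $\beta$ and with $q(w)=\nu(w)\in P$ for every word $w$, including $w=1$.

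The map $\Delta(f,g)=q(fg)-q(f)q(g)$ is quadratic in each argument and vanishes on pairs of words. For a word $w$,
$$\beta(fw,f'w)=\nu(w)\beta(f,f'),\qquad
\beta(wg,wg')=\{gg'^*w^*w\}=\nu(w)\beta(g,g').$$
Also,
$$\beta(fg,f'g')+\beta(fg',f'g)=\{f\,d(gg'^*)\,f'^*\}=\beta(f,f')\beta(g,g').$$
Thus each single polarization of $\Delta$ vanishes when the other argument is a word, and the double polarization vanishes. Expanding $f$ and $g$ in words gives $\Delta=0$.

Fact 1 now gives $\phi$, and $\phi(\operatorname{tr}f)=\beta(f,1)=\{f\}$. It suffices to check the second formula for $c=\det f$. The quadratic maps $f\mapsto q(f)\{a\}$ and $f\mapsto\{\nu(f)a\}$ agree on words, and both have polar form $\{a\,d(fg^*)\}$. So they are equal. ∎

A central polynomial of $M_2(K)$ defines a conjugation-invariant scalar function, that is, an element of $C$. Let $Z_N\subset C$ be the subalgebra generated by all substitution instances of central polynomials in at most $N$ variables.

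**Proposition 3.4.** *If $2m\ge N+2$, then $z_m\notin Z_N$.*

*Proof.* Let $B_N\subset B$ be the sum of $P$ and the image of $H_N+\Omega^{\rm odd}$ in $\Omega/H_0$. It is a subalgebra: $\{a\}\{b\}=0$ if $a$ or $b$ is closed, and $a\,db$ is odd if $a$ and $b$ are odd. By Lemma 3.2, $\phi(z_m)=\{\omega_1\cdots\omega_{2m}\}\notin B_N$.

It therefore suffices to show that $\phi(\theta h)\in B_N$ for every central polynomial $h(x_1,\dots,x_N)$ and every substitution $\theta$. We may assume that $h$ has no constant term.

Modulo the ideal generated by traces, the determinant is additive and multiplicative. So Fact 1 lets us write
$$h=p(\det x_1,\dots,\det x_N)+\sum_jc_j\operatorname{tr}f_j,\qquad c_j\in C_N,\ f_j\in F_N,$$
where $p$ is a commutative polynomial. At $x_i=\operatorname{diag}(\alpha_i,0)$, the value $\operatorname{diag}(h(\alpha),0)$ must be scalar. Hence $h$ vanishes on scalar matrices. All traces vanish on scalar matrices too, so $p(\alpha_1^2,\dots,\alpha_N^2)=0$ for all $\alpha_i\in K$. Thus $p=0$.

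Put $a=\sum\pi(c_j)f_j=a^{\rm ev}+a^{\rm odd}$. Then $da=\pi(h)$. This element is even, because $h$ comes from $F$. Since $d$ reverses parity, $a^{\rm ev}$ is closed. Lemmas 3.3 and 3.1 give
$$\phi(\theta h)=\{\theta a\}=\{\theta a^{\rm ev}+\theta a^{\rm odd}\}\in B_N.\qquad∎$$

## 4. The central polynomials $z_m$

In this section we work over $\mathbb Z$. We use an ideal of polynomials that absorbs traces, an idea due to Razmyslov [Ra].

**Proposition 4.1.** *For $m\ge2$ there are integers $k_i$ and words $f_i,g_i$ in $x_1,\dots,x_{2m}$ such that each $f_ig_i$ has degree 2 in each of these variables and*
$$\sum_ik_i\,f_i\,y\,g_i=z_m\,\bar y\tag{2}$$
*holds for $2\times2$ matrices over every commutative ring.*

*Proof.* Let $R$ be the ring of generic $2\times2$ matrices over $\mathbb Z$, and let $R'$ be the ring generated by $R$ and its traces. Write $a\circ b=ab+ba$. The letters $c,c'$ denote commutators of elements of $R$, and the other letters denote arbitrary elements of $R$. The polarized Cayley–Hamilton identity gives
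$$c\circ y=\operatorname{tr}(y)c+\operatorname{tr}(cy),\tag{3}$$
$$[y\circ a,b]=\operatorname{tr}(y)[a,b]+\operatorname{tr}(a)[y,b].\tag{4}$$
Let $J$ be the ideal of $R$ generated by all $[c,a]$ and all $2cc'$. Write $\equiv$ for congruence modulo the additive subgroup $J$ of $R'$.

*Step 1: $J$ is an ideal of $R'$.* By (4),
$$\operatorname{tr}(y)[c,a]=[y\circ c,a]\equiv2c[y,a]\equiv0.\tag{5}$$
Next put $W=\operatorname{tr}(y)\,([a,b]\circ[e,f])$. Since $c\circ c'\in J$, equation (4) shows that $W$ changes sign modulo $J$ when $y$ is exchanged with $a$ or with $e$. So $W$ is skew-symmetric modulo $J$ in all five arguments. The Amitsur–Levitzki identity
$$[a,b]\circ[e,f]-[a,e]\circ[b,f]+[a,f]\circ[b,e]=0$$
therefore gives $3W\equiv0$.

On the other hand, with $c=[e,f]$, equations (3) and (5) give
$$W=\operatorname{tr}(y)\operatorname{tr}(c[a,b])=\operatorname{tr}(y)\operatorname{tr}([c,a]b)\equiv-\operatorname{tr}(y)\operatorname{tr}(b)[c,a].$$
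This is symmetric in $y$ and $b$, so $2W\equiv0$. Hence $W\equiv0$. Since $2cc'=c\circ c'+[c,c']$, we get $2\operatorname{tr}(y)cc'\in J$. Together with (5), this proves Step 1.

*Step 2: $z_m\in J$.* We compute in $R'/J$, where the commutators $c$ are central. Put
$$c_k=[x_{2k-1},x_{2k}],\qquad\Pi=c_1\cdots c_m,\qquad x=x_1\cdots x_{2m}.$$
Since $m\ge2$, we have $2\Pi=0$. By (3), $\operatorname{tr}(cy)=c(2y-\operatorname{tr}y)$. Applying this $m$ times gives
$$z_m=(-1)^m\Pi\operatorname{tr}x .$$
If $c_k$ contains $x_i$, then $\operatorname{tr}(c_kx_i)=0$, so $c_k\operatorname{tr}x_i=2c_kx_i$. Hence $\Pi\operatorname{tr}x_i=0$ for $i\le2m$. Also $[a,e][a,b]=[a,ab,e]=0$, so $\Pi[x_i,x_j]=0$ for $i,j\le2m$. Therefore
$$\Pi\operatorname{tr}x=\Pi(x+\bar x_{2m}\cdots\bar x_1)=\Pi(x+x_{2m}\cdots x_1)=2\Pi x=0 .$$

By the two steps, $z_m\bar y\in J\subset R$ for a new generic matrix $y$. Taking the appropriate multihomogeneous component gives (2). ∎

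**Proof of Theorem B.** Setting $y=1$ in (2) shows that $\sum k_if_ig_i$ is a central polynomial with value $z_m$. Any finite set of central polynomials generates a T-subalgebra whose image in $C$ lies in some $Z_N$. By Proposition 3.4, this image misses $z_m$ for large $m$. ∎

## 5. Proof of Theorem A

Fix $n\ge4$. Let $\Gamma$ be the quiver with vertices $0,1,\dots,n-3$ and the following arrows:

- loops $x_1,x_2,\dots$ at vertex $1$;
- arrows $u:0\to1$ and $v:1\to0$, and a loop $s$ at vertex $0$;
- the arrows of a path $\rho:(n-3)\to\cdots\to2\to0$.

For $n=4$, $\rho$ is the trivial path at $0$. Paths compose from left to right. A representation with dimension vector $(d_i)$ assigns a $d_i\times d_j$ matrix to each arrow $i\to j$. We call the arrows other than the $x_i$ *frame arrows*.

With the notation of (2), define
$$\xi_m=\rho\,\Big[s,\ \sum_ik_i\,uf_iv\,ug_iv\Big]\in\mathbb Z\Gamma .$$

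**Lemma 5.1.** *The element $\xi_m$ vanishes in every complex representation with $\sum d_i\le n$.*

*Proof.* Each path in $\xi_m$ visits every vertex, so we may assume that all $d_i\ge1$. Then $d_0+d_1\le4$.

If $d_0=1$, the commutator vanishes. If $d_1=1$, the sum vanishes, by (2) applied to scalar matrices. If $d_0=d_1=2$, then by (2) the sum equals
$$z_m\,u\,\overline{vu}\,v=z_m\det u\,\det v .$$
This is scalar, so it commutes with $s$. ∎

We now remove the vertex idempotents. We use commuting variables in the way Formanek did in his construction of central polynomials [Fo].

**Lemma 5.2.** *There is an identity $\Xi_m$ of the ring $M_n(\mathbb Z)$ that takes a nonzero scalar multiple of $\xi_m$ as a value in $K\Gamma$.*

*Proof.* All paths in $\xi_m$ have the same initial vertex and the same multiset of arrows. For such a path $\gamma=a_1\cdots a_\ell$, with successive vertices $i_0,\dots,i_\ell$, put
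$$\Psi_\gamma(Y_0,\dots,Y_\ell)=\prod_{(j,k):\ i_j<i_k}(Y_j-Y_k).$$
Regard the arrows as free variables, and add a variable $y$. Obtain $\hat\gamma$ from $\Psi_\gamma$ by replacing each monomial $Y_0^{b_0}\cdots Y_\ell^{b_\ell}$ with $y^{b_0}a_1y^{b_1}\cdots a_\ell y^{b_\ell}$. If $\xi_m=\sum c_\gamma\gamma$, set $\Xi_m=\sum c_\gamma\hat\gamma$.

In $K\Gamma$, put $y=\sum\alpha_ie_i$, where the $e_i$ are the vertex idempotents and the $\alpha_i\in K$ are distinct. Then $\Xi_m$ takes the value $\prod_{i<j}(\alpha_i-\alpha_j)^{n_in_j}\,\xi_m$, where $n_i$ is the common number of visits to vertex $i$.

It remains to show that $\Xi_m$ vanishes on $M_n(\mathbb C)$. By density and conjugation, we may take $y=\operatorname{diag}(y_1,\dots,y_n)$. Let the arrows be generic $n\times n$ matrices. The $(p,q)$ entry of $\Xi_m$ is
$$\sum_\gamma c_\gamma\sum_{p=p_0,p_1,\dots,p_\ell=q}\Psi_\gamma(y_{p_0},\dots,y_{p_\ell})\,(a_1)_{p_0p_1}\cdots(a_\ell)_{p_{\ell-1}p_\ell}.$$
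Fix a commutative monomial $M$ in the matrix entries that occurs in this sum. Together with $p$, it determines the multiset of pairs $(i_j,p_j)$. Indeed, this multiset consists of $(i_0,p)$ and one pair $(\text{endpoint of }a,\ q')$ for each factor $a_{p'q'}$ of $M$. So $\Psi_\gamma$ takes the same value $\psi$ on all terms contributing to $M$.

If $\psi=0$, the coefficient of $M$ is zero. Otherwise the sets $I_i=\{p_j:i_j=i\}$ are pairwise disjoint. Assign to each arrow $a:i\to j$ the $I_i\times I_j$ submatrix of $a$. This is a generic representation of total dimension at most $n$. The coefficient of $M$ above is $\psi$ times its coefficient in the $(p,q)$ entry of $\xi_m$ in this representation. That coefficient is zero by Lemma 5.1. ∎

Call a path *full* if it starts where $\rho$ starts, uses $u$ and $v$ twice each, and uses every other frame arrow once. The full paths are of three types,
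$$\rho\,s\,ufv\,ugv,\qquad\rho\,ufv\,s\,ugv,\qquad\rho\,ufv\,ugv\,s,$$
where $f,g$ are words in the $x_i$. Define a linear map $h:K\Gamma\to F$ by
$$h(\rho\,s\,ufv\,ugv)=fg,$$
and by $h=0$ on all other paths. Then $h(\xi_m)$ is a central polynomial with value $z_m$.

We identify $F$ with the span of the paths in the loops $x_i$, with unit $e_1$. Every substitution extends to an endomorphism of $K\Gamma$ that fixes the vertices and frame arrows. This endomorphism commutes with $h$.

**Lemma 5.3.** *If $\eta\in K\Gamma$ is a value of an identity of $M_n(K)$, then $h(\eta)$ is a central polynomial of $M_2(K)$.*

*Proof.* A representation with dimension vector $(2,2,1,\dots,1)$ is a homomorphism $K\Gamma\to M_n(K)$, so it kills $\eta$. By rescaling the frame arrows and multiplying by a vertex idempotent, we see that the part of $\eta$ supported on full paths also vanishes in all these representations. If $n>4$, then $\rho$ can be an arbitrary row vector, so we may omit it.

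Fix values of the $x_i$ in $M_2(K)$. Let $\sum\alpha_{f,g}\,\rho\,s\,ufv\,ugv$ be the part of $\eta$ of the first type, and put
$$a=\sum\alpha_{f,g}\,f\otimes g\in M_2(K)\otimes M_2(K).$$
Write $\mathbf u_1,\mathbf u_2$ for the rows of $u$, and $\mathbf v_1,\mathbf v_2$ for the columns of $v$. Let $E_{jk}$ be the matrix units. We make two evaluations.

- Take $s=E_{11}$ and $\mathbf v_1=0$. Then $vs=0$, so paths of the second and third types vanish. The $(1,2)$ entry gives $(\mathbf u_1\otimes\mathbf u_2)\,a\,(\mathbf v_2\otimes\mathbf v_2)=0$.
- Take $s=E_{12}$ and $\mathbf u_1=0$. Paths of the second and third types have zero first row. The $(1,1)$ entry gives $(\mathbf u_2\otimes\mathbf u_2)\,a\,(\mathbf v_2\otimes\mathbf v_1)=0$.

So the $4\times4$ matrix $a$ kills the three-dimensional span of the columns $\mathbf v\otimes\mathbf v$. It is also killed by the three-dimensional span of the rows $\mathbf u\otimes\mathbf u$. Such matrices form a one-dimensional space, spanned by $1\otimes1-\sum E_{jk}\otimes E_{kj}$. Multiplying the two tensor factors sends this element to a scalar matrix. Hence $\sum\alpha_{f,g}fg$ is scalar. ∎

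**Lemma 5.4.** *If $\eta\in K\Gamma$ is a value of an identity of $M_n(K)$ in $N$ variables, then the image of $h(\eta)$ in $C$ lies in $Z_{N+4}$.*

*Proof.* Let $\eta=G(p_1,\dots,p_N)$, and write
$$p_j=\epsilon_j+b_j+\sum_\gamma\mu_{j\gamma}\gamma .$$
Here $\epsilon_j$ is a linear combination of the $e_i$ with $i\ne1$, we have $b_j\in F$, and $\gamma$ ranges over finitely many paths containing a frame arrow.

Introduce variables $X_j$ and $X_\gamma$. Decompose $G(X_j+\sum_\gamma\mu_{j\gamma}X_\gamma)$ into components $G'$ that are homogeneous in each $X_\gamma$. Since $K$ is infinite, each $G'$ is an identity of $M_n(K)$. The element $\eta$ is the sum of the values $\eta'=G'(\epsilon_j+b_j;\gamma)$.

Suppose $h(\eta')\ne0$. Then the paths $\gamma$ that occur in $G'$ contain at most four occurrences of $u$ and $v$ altogether. Each maximal run of loops $x_i$ in these paths follows a $u$ or precedes a $v$. So there are at most four runs.

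Replace each $b_j$ by $x_j$, and replace the runs by distinct loops among $x_{N+1},\dots,x_{N+4}$. This gives a value $\eta''$ of $G'$ that involves no loops $x_i$ with $i>N+4$. Moreover, $\eta'=\theta\eta''$ for a substitution $\theta$. By Lemma 5.3, $h(\eta'')$ is a central polynomial. So $h(\eta')=\theta h(\eta'')$ has image in $Z_{N+4}$. ∎

**Proof of Theorem A.** Choose $m$ with $2m\ge N+8$. Suppose $\Xi_m$ follows over $K$ from identities of $M_n(K)$ in at most $N$ variables. Use two further variables for left and right multipliers. Then $\Xi_m$ is a linear combination of substitution instances of identities in $N+2$ variables.

By Lemma 5.2, $\xi_m$ is a linear combination of values of these identities. Lemma 5.4 gives $z_m\in Z_{N+6}$, contradicting Proposition 3.4.

Every identity of $M_n(\mathbb Z)$ vanishes on generic matrices, so it holds in $M_n(K)$. A finite basis for either $M_n(K)$ or $M_n(\mathbb Z)$ would therefore contradict what we have just proved. ∎

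## 6. Proof of Theorem C

Let $I\subset F$ be the ideal of identities of $M_2(K)$. Let $I_N$ be the ideal generated by all substitution instances of its elements of degree at most $N$. We prove that $I=I_N$ for some $N$.

By Lemma 2.2, every identity is a combination of triple commutators. In characteristic 2, equation (4) says that triple commutators absorb traces:
$$\operatorname{tr}(y)\,[a,b,c]=[a,b,y,c].\tag{6}$$
We first bound the relations among triple commutators with traces allowed. We then use (6) to remove the traces.

### Two presentations of $T$

Let $\mathcal C$ be the symmetric algebra of the vector space $F/K$. Denote the generator corresponding to $f$ by $\tau(f)$; it is a formal trace. For a word $w$, give $\tau(w)$ the degree of $w$. The algebra $\mathcal E=F\otimes\mathcal C$ maps onto $T$ by $\tau(f)\mapsto\operatorname{tr}f$.

Let $A$ be the free algebra on letters $x_i,x_i^*$. Let $f\mapsto f^*$ be the antihomomorphism $F\to A$ with $x_i\mapsto x_i^*$. The algebra $A$ maps onto $T$ by $x_i^*\mapsto\bar x_i$.

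**Lemma 6.1.**

(a) *The kernel of $\mathcal E\to T$ is generated by the elements*
$$\chi(f,g)=\tau(f)\tau(g)+\tau(fg)+f\tau(g)+g\tau(f)+[f,g]\qquad(f,g\in F).$$

(b) *The kernel of $A\to T$ is generated by the elements $[w+w^*,x_j]$ and $[w+w^*,x_j^*]$, where $w\in F$ is a word of length 1, 2 or 3.*

*Proof.* All these relations hold in $T$. In each case it suffices to show that Lemma 2.1 applies to the quotient, since it then supplies an inverse map.

In (a), the relations say exactly that $f\mapsto f+\tau(f)$ is an antihomomorphism.

In (b), we show by induction on length that $t(w)=w+w^*$ is central. Whenever $t(b)$ is central,
$$t(ab)+t(ba)=[a,b]+[a^*,b^*]=[t(a),b].\tag{7}$$
Let $k\ge4$, and assume the claim for lengths less than $k$. By (7), the value of $t$ on words of length $k+1$ is unchanged by cyclic rotation through two letters, and through three letters. It is therefore unchanged by rotation through one letter. Applying (7) again shows that $[t(w),x_j]=0$ when $w$ has length $k$. Since $x_j+x_j^*$ is central, $t(w)$ is central. ∎

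### A chain condition

Let $\mathfrak S$ be the group of permutations of the indices, and let $Q=T/T\mathfrak aT$.

**Lemma 6.2.** *Let $V$ be a finite direct sum of tensor powers of the permutation module $\bigoplus_iKx_i$. Then the $\mathfrak S$-stable $Q$-subbimodules of $Q\otimes V\otimes Q$ satisfy the ascending chain condition.*

*Proof.* We may assume that $V$ is a single tensor power, say the $k$-th.

First let $S$ be a polynomial ring as in Fact 2. Adjoin $k$ new rows of variables. Then $S\otimes V$ is the component of degree one in each new row. An $S$-submodule is recovered from the ideal it generates by taking this component. So the $\mathfrak S$-stable submodules of $S\otimes V$ satisfy the chain condition.

Next adjoin central variables $r_i$ to $\Omega$, and put $U=\Omega[r]\otimes\Omega[r]^{\rm op}$. Filter $U$ by total degree in the two copies of the $x_i$. Its associated graded algebra is commutative and is generated by six rows of variables. Passing to associated graded submodules gives the chain condition for $U\otimes V$.

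The subalgebra $U_0=\Omega^{\rm ev}[r]\otimes\Omega^{\rm ev}[r]^{\rm op}$ is the identity component of a $(\mathbb Z/2)^2$-grading of $U$. So every $U_0$-submodule $Y$ of $U_0\otimes V$ satisfies $UY\cap(U_0\otimes V)=Y$. The chain condition therefore holds for $U_0\otimes V$.

Finally, $T$ is generated by the $x_i$ and the $\operatorname{tr}x_i$. By Lemma 2.2, $Q$ is an equivariant quotient of $\Omega^{\rm ev}[r]$, with $r_i\mapsto\operatorname{tr}x_i$. Thus $Q\otimes Q^{\rm op}$ is an equivariant quotient of $U_0$. ∎

### Relations among triple commutators

Put $\mathcal M=F^{\otimes5}\otimes\mathcal C$, and write its pure tensors as $p\langle a,b,c\rangle q\,\gamma$. It is a graded $\mathcal E$-bimodule: $F$ acts on the outer factors $p$ and $q$, and $\mathcal C$ acts centrally. Substitutions act on all factors.

Define $\partial:\mathcal M\to T$ by replacing $\langle a,b,c\rangle$ with $[a,b,c]$ and $\tau$ with $\operatorname{tr}$. Let $\mathcal S=\ker\partial$. Let $\mathcal S_N$ be the subbimodule generated by all substitution instances of elements of $\mathcal S$ of degree at most $N$.

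**Proposition 6.3.** *We have $\mathcal S=\mathcal S_N$ for some $N$.*

*Proof.* The quotient $\mathcal M'=\mathcal M/\mathcal S_7$ has three properties.

(i) *It is a $T$-bimodule.* The elements $\chi(f,g)\,p\langle a,b,c\rangle$ and $\langle a,b,c\rangle q\,\chi(f,g)$ are instances of elements of $\mathcal S$ of degree 6. Now apply Lemma 6.1(a).

(ii) *It satisfies $\partial(\mu)\mu'=\mu\,\partial(\mu')$*, the Peiffer identity of crossed modules. Indeed,
$$[a,b,c]\,p\,\langle a',b',c'\rangle-\langle a,b,c\rangle\,p\,[a',b',c']$$
is an instance of an element of $\mathcal S$ of degree 7.

(iii) *It is generated by the symbols $\langle a,b,c\rangle$ with $a,b,c$ nonempty words of total length at most 4.* Symbols with an entry 1 vanish in $\mathcal M'$. If $a,b,c$ are nonempty words with $abc=x_1\cdots x_5$, Lemma 2.2 gives a multilinear relation in $\mathcal S_5$ that expresses $\langle a,b,c\rangle$ through shorter symbols. Substituting nonempty words in these relations shortens every symbol of total length at least 5.

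Let $V_1$ have as basis the symbols in (iii). Let $V_2$ have one basis element for each relation listed in Lemma 6.1(b). Give these elements their natural degrees. Then $V=V_1\oplus V_2$ is of the form allowed in Lemma 6.2.

On $\mathcal B=A\otimes V\otimes A$, define two $A$-bimodule maps.

- The map $\delta:\mathcal B\to A$ sends $\langle a,b,c\rangle$ to $[a,b,c]$, and sends each basis element of $V_2$ to its relation.
- The map $\psi:\mathcal B\to\mathcal M'$ sends $\langle a,b,c\rangle$ to its class, and kills $V_2$.

The image $L$ of $\delta$ is an ideal with $A/L=Q$. The map $\psi$ is onto by (iii), and $\partial\psi(b)$ is the image of $\delta b$ in $T$. If $\partial\psi(b)=0$, Lemma 6.1(b) lets us subtract from $b$ an element of $A\otimes V_2\otimes A$ so that the result lies in $\ker\delta$. Hence
$$\psi(\ker\delta)=\mathcal S/\mathcal S_7.\tag{8}$$

Let $\mathcal Y$ be the span of the elements $\delta(b)b'-b\,\delta(b')$, for $b,b'\in\mathcal B$. It lies in $\ker\delta$, and by (ii) it lies in $\ker\psi$. We claim that
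$$\ker\delta\cap(L\mathcal B+\mathcal BL)\subset\mathcal Y.\tag{9}$$
By Fact 3, $\delta$ has a left $A$-linear section $\sigma:L\to\mathcal B$. The left $A$-linear map $\kappa=1-\sigma\delta$ is a projection onto $\ker\delta$. For $b,b'\in\mathcal B$,
$$\kappa(\delta(b)b')=\delta(b)\kappa(b')=\delta(b)\kappa(b')-b\,\delta(\kappa b')\in\mathcal Y .$$
So $\kappa(L\mathcal B)\subset\mathcal Y$. Since $\mathcal BL\subset L\mathcal B+\mathcal Y$, the claim follows.

Now $\mathcal B/(L\mathcal B+\mathcal BL)=Q\otimes V\otimes Q$. For each $N$, the elements of $\ker\delta$ of degree at most $N$ generate an $\mathfrak S$-stable subbimodule of this quotient. By Lemma 6.2, this chain stabilizes at some $N\ge7$. By (9), $\ker\delta$ is then generated by $\mathcal Y$ and its elements of degree at most $N$. Applying $\psi$ and (8) gives $\mathcal S=\mathcal S_N$. ∎

### Removing the traces

Fix $N\ge7$ with $\mathcal S=\mathcal S_N$. Define $\Phi:\mathcal M\to F/I_{N+1}$ by
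$$\Phi\big(p\langle a,b,c\rangle q\;\tau(y_1)\cdots\tau(y_k)\big)=p\,[a,b,y_1,\dots,y_k,c]\,q .$$
The right side vanishes if some $y_j=1$. It is symmetric in the $y_j$, because by (6) the polynomial $[a,b,y,y',c]-[a,b,y',y,c]$ is an identity of degree 5. So $\Phi$ is well defined.

The map $\Phi$ is an $F$-bimodule map, and it commutes with substitutions. By (6), $\Phi(\mu)$ has image $\partial\mu$ in $T$. Since its defining formula preserves degree, $\Phi$ kills all instances of elements of $\mathcal S$ of degree at most $N+1$.

We next claim that
$$\Phi(\chi(f,g)\mu')=0\qquad\text{for all }f,g\in F,\ \mu'\in\mathcal M.\tag{10}$$
For $\mu'=p\langle a,b,c\rangle q$, the argument of $\Phi$ is an instance of an element of $\mathcal S$ of degree 7. The general case reduces to this one by repeated use of
$$\Phi\big(e\,p\langle a,b,c\rangle q\,\tau(y)\big)=\Phi\big(e\,p\langle[a,b],y,c\rangle q\big)\qquad(e\in\mathcal E).$$

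Let $\mu$ be an instance of an element of $\mathcal S$ of degree at most $N$. Then $\Phi(\mu)=0$. Also $\Phi(\tau(f)\mu)=0$ for every $f\in F$, because $\tau(f)\mu$ is an instance of an element of $\mathcal S$ of degree at most $N+1$. For $\gamma\in\mathcal C$, equation (10) gives
$$\Phi(\tau(f)\tau(g)\gamma\mu)=\Phi(\tau(fg)\gamma\mu)+f\,\Phi(\tau(g)\gamma\mu)+g\,\Phi(\tau(f)\gamma\mu)+[f,g]\,\Phi(\gamma\mu).$$
Induction on the number of formal traces yields $\Phi(\mathcal C\mu)=0$. Hence $\Phi$ kills $\mathcal S_N=\mathcal S$.

Finally, let $G\in I$. By Lemma 2.2, we can write $G=\sum p_j[a_j,b_j,c_j]q_j$ in $F$. The element $\mu=\sum p_j\langle a_j,b_j,c_j\rangle q_j$ lies in $\mathcal S$, so $G+I_{N+1}=\Phi(\mu)=0$. Thus $I=I_{N+1}$.

Since $K$ is infinite, all identities now follow from those of degree at most $N+1$ in $x_1,\dots,x_{N+1}$. These form a finite-dimensional space. This space is stable under adding constants to the variables, so the conclusion also holds if only substitutions without constant terms are allowed. This proves Theorem C. ∎
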